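\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{utver}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{exa}[theor]{Example}
\newtheorem{rem}[theor]{Remark}

\newcommand{\CH}{\mathop{\rm CH}\nolimits}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\A{\mathbb A}

\begin{document}

\title[Weighted complete intersections]{Weighted complete intersections:
stable irrationality in every dimension and index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Very general hypersurfaces of degree at least four in projective space were recently shown to be stably irrational in all dimensions. For their weighted counterparts, such as double covers and del Pezzo varieties of degree one, the results known to us bound the dimension or the index in terms of the degrees.

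We remove these bounds. A very general smooth Fano weighted complete intersection of dimension at least four has no decomposition of the diagonal, unless possibly it is an ordinary intersection of quadrics and cubics or a quartic double cover. In particular, for every $N\geqslant4$ there are stably irrational Fano $N$-folds of index $N-1$, which is the largest index possible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Weighted complete intersections}
Give the coordinates $\xi_0,\ldots,\xi_M$ positive integer weights $a_0,\ldots,a_M$, and let $\PP=\PP(a_0,\ldots,a_M)$ be the resulting complex weighted projective space. For $k\geqslant2$, denote by $\PP_k\subset\PP$ the locus where all coordinates of weight not divisible by $k$ vanish. Homogeneous polynomials $f_1,\ldots,f_c$ of weighted degrees $d_1\leqslant\cdots\leqslant d_c$ define a subscheme $X\subset\PP$ of expected dimension $N=M-c$.

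\begin{defin}\label{defwci}
1. We call $X$ a {\it smooth weighted complete intersection} if it is smooth of dimension $N$, it misses every $\PP_k$, and no degree $d_j$ equals a weight $a_i$.

2. It is {\it Fano} if its {\it index} $\sum a_i-\sum d_j$ is positive, and {\it ordinary} if all weights equal $1$.

3. It is {\it very general} if the coefficients of $f_1,\ldots,f_c$ are algebraically independent over $\Q$.

4. A smooth projective variety $X$ is {\it $\CH_0$-trivial} if $\deg:\CH_0(X_L)\to\Z$ is an isomorphism for every extension $L$ of the ground field.
\end{defin}

Part 1 is the usual notion of a smooth well formed complete intersection which is not an intersection with a linear cone, see \cite{dimca}. Part 4 is equivalent to the existence of an integral decomposition of the diagonal \cite[Lemma 1.3]{acp}. Stably rational and, more generally, retract rational varieties have this property \cite[Lemme 1.5]{cp}. Since the work of Voisin \cite{voisin} and Colliot-Th\'el\`ene--Pirutka \cite{cp}, it has been disproved for many very general Fano varieties by degeneration.

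\begin{exa}\label{exaknown}
{\bf (1) Ordinary hypersurfaces.} Totaro \cite{totaro} treated degrees at least linear in $N$, and Schreieder \cite{sch} degrees at least logarithmic in $N$. The latter bound was refined in \cite{ls} and extended to complete intersections in \cite{lz}. After Ottem's result on quartic sixfolds \cite{ottem}, the dependence on $N$ was removed by Hotchkiss \cite{hotchkiss} for degrees at least 5, and by B\"ohning, von Bothmer, Pirutka and Zhang \cite{bbpz} for quartics. See also Liang and Xu \cite{lx}, who cover quartics in characteristic two.

{\bf (2) Weighted hypersurfaces.} Threefolds are treated in \cite{voisin, ht}, and quartic double fourfolds in \cite{hpt}. Okada \cite{okada} treats smooth weighted hypersurfaces whose index is small compared to the degree, including all those of index one. Double covers of $\PP^N$ are treated in \cite{sch} when the branch degree is at least logarithmic in $N$.
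\end{exa}

For fixed degrees, the results of (2) reach only finitely many dimensions. Our aim is to reach all of them.

\subsection{Two series of examples}
A {\it del Pezzo variety of degree one} is a smooth sextic in $\PP(1^N,2,3)$, where $1^N$ stands for $N$ weights equal to 1. Its dimension is $N$ and its index is $N-1$.

\begin{theor}[proved in Section \ref{sproof}]\label{thdp}
Let $N\geqslant4$. The following varieties are not $\CH_0$-trivial, and hence are neither stably nor retract rational.

1. A very general del Pezzo variety of degree one and dimension $N$.

2. A very general Fano double cover of $\PP^N$ with branch divisor of degree at least $6$.
\end{theor}

The only Fano $N$-folds of index at least $N$ are the projective space and the quadric. So the index in Part 1 cannot be increased.

\begin{exa}\label{exadp4}
To see what the degeneration looks like, take an affine chart of $\PP(1^4,2,3)$ with coordinates $x_1,x_2,x_3,y,w$ of weights $1,1,1,2,3$. Fix a transcendental number $s$ and consider the sextic
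$$w^2+x_3y^2+t^2\bigl(s\,x_1x_2(1+x_1x_2+x_1x_3+x_2x_3)^2-x_1^2x_2^2x_3\bigr)=0.$$
Rescaling $y$ and $w$ by $t$ turns it into an affine conic bundle $Y$ over the torus $(\C^*)^3$. We shall see that the symbol $\{x_1,x_2,x_3\}$ is non-zero on $Y$ but vanishes at infinity. This obstructs $\CH_0$-triviality for all sextics that degenerate to $Y$.
\end{exa}

\subsection{The general case}

\begin{theor}[proved in Section \ref{sproof}]\label{thmain}
Let $X$ be a very general smooth Fano weighted complete intersection of dimension $N\geqslant4$. Assume that $X$ is neither

-- an ordinary complete intersection with all $d_j\leqslant3$, nor

-- a quartic double cover of $\PP^N$, i.e.\ a quartic in $\PP(1^{N+1},2)$.

\noindent Then $X$ is not $\CH_0$-trivial. In particular, it is neither stably nor retract rational.
\end{theor}

\begin{rem}
1. Among all families with a weight greater than 1, only the quartic double covers are left out. We prove nothing about them, nor about intersections of quadrics and cubics. Among hypersurfaces of degree at least three, the excluded families are exactly the del Pezzo varieties of degrees 2 and 3.

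2. We claim no novelty for the ordinary case of the theorem, which rests on \cite{hotchkiss, bbpz} for hypersurfaces. We do not use these papers, because we need an explicit degeneration with room for the coordinates of higher weight.

3. The obstruction is that of Schreieder \cite{sch}: a symbol killed by a Pfister form, whose non-vanishing is detected by a second degeneration. Degenerating affine rather than projective varieties is taken from \cite{ls, lz}. Pfister forms also underlie the treatment of quartics in \cite{bbpz}, and rescalings of affine quartics by powers of the parameter are used in \cite{lx}.
\end{rem}

The weights cause two difficulties. First, a coordinate of weight $d_c/2$ can be squared, but its square cannot be multiplied by anything. This prescribes one of the coefficients of the Pfister form. Second, the construction is carried by the coordinates of weight one, and these might be outnumbered by the others. We show that smoothness and the Fano condition always leave enough of them.

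\subsection{Structure of the paper}
Section \ref{stool} collects what we need about symbols and specialization. In Section \ref{smodel}, we introduce model varieties, such as $Y$ in Example \ref{exadp4}, and show that they carry non-trivial zero-cycles. Section \ref{schain} presents model varieties as limits of hypersurfaces of degrees 6 and 4. In Section \ref{swci}, we count the coordinates of a weighted complete intersection and prove the theorems.

\section{The specialization toolkit}\label{stool}

\subsection{Symbols}
In this subsection $E$ is a field containing $\C$, and $k_n(E)$ is its $n$-th Milnor $K$-group modulo 2. Since $-1$ is a square, we have $\{a,a\}=0$ and $\{a,1+a\}=0$. For $x\in(E^*)^n$, put
$$\alpha(x):=\{x_1,\ldots,x_n\}\in k_n(E).$$
The first part of the next lemma is a classical property of Pfister forms \cite{el}. We include its short proof.

\begin{lemma}\label{lpfister}
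Assume that $\alpha(x)\ne0$, and that $m_1,\ldots,m_r\in\Z^n$ are pairwise distinct modulo $2$. Let $h_1,\ldots,h_r\in E$ be not all zero.

1. We have $\sum_i x^{m_i}h_i^2\ne0$.

2. If $E$ is complete for a discrete valuation $v$ trivial on $\C$, then
$$v\Bigl(\sum\nolimits_i x^{m_i}h_i^2\Bigr)=\min\nolimits_i v(x^{m_i}h_i^2).$$
\end{lemma}

\begin{proof}
1. Absorbing squares into the $h_i$, it is enough to consider $\pi_n(h)=\sum_{m\in\{0,1\}^n}x^mh_m^2$. Write $\alpha_n=\alpha(x)$. We prove by induction on $n$ that, for $h\ne0$,
$$\pi_n(h)\ne0\quad\mbox{and}\quad\alpha_n\cdot\{\pi_n(h)\}=0.$$
This is clear for $n=0$. For $n>0$, write $\pi_n(h)=f+x_ng$, where $f$ and $g$ are values of $\pi_{n-1}$. Since $\alpha_{n-1}\ne0$, the inductive hypothesis shows that $f$ and $g$ are not both zero, and that $\alpha_{n-1}$ annihilates the symbol of each non-zero one.

If $f=0$ or $g=0$, the claim follows from this and $\{x_n,x_n\}=0$. Otherwise put $y=x_ng/f$, so that $\alpha_n=\alpha_{n-1}\cdot\{y\}$. Then $y\ne-1$, because $\alpha_n\ne0$. Thus $\pi_n(h)=f(1+y)\ne0$, and
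$$\alpha_n\cdot\{\pi_n(h)\}=\alpha_n\cdot\{f\}+\alpha_{n-1}\cdot\{y,1+y\}=0.$$

2. Let $S$ be the sum, and let $S_1=x^{m_1}h_1^2$ be a term of minimal valuation. If $v(S)>v(S_1)$, then $1-S/S_1=u^2$ for a unit $u$, by Hensel's lemma. Replacing $h_1$ with $uh_1$ makes the sum vanish, which contradicts Part 1.
\end{proof}

We shall also use Weil reciprocity \cite[Proposition 7.4.4]{gs}. For a smooth projective curve $C$ over a field $L$ and a class $\beta\in k_{n+1}(L(C))$, it states that
$$\sum\nolimits_{P\in C}N_{L(P)/L}\,\partial_P\beta=0\in k_n(L).\eqno{(*)}$$
Here the sum is over closed points, $\partial_P$ is the residue, and $N$ is the norm.

\subsection{Affine limits}
Assume that $a_0=1$, so that the chart $\xi_0\ne0$ of $\PP$ is the affine space $\A^M$. Homogeneous polynomials of degree $d$ become arbitrary polynomials of weighted degree at most $d$ in this chart. Split its coordinates into $x=(x_1,\ldots,x_n)$ and $y=(y_1,\ldots,y_{M-n})$, and let $T=(\C^*)^n$ be the torus with coordinates $x$.

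\begin{defin}\label{deflimit}
Let $F_1,\ldots,F_c\in\C[t][x,y]$ have weighted degrees at most $d_1,\ldots,d_c$. Consider a substitution
$$y_i=\mu_i(x)+t^{\lambda_i}z_i,\qquad \mu_i\in\C[x^{\pm1}],\quad\lambda_i\in\Z_{\geqslant0},$$
which takes each $F_j$ to $t^{l_j}\bigl(\Phi_j(x,z)+O(t)\bigr)$ for some $l_j\geqslant0$. Then the scheme
$$Y=\{\Phi_1=\cdots=\Phi_c=0\}\subset T\times\A^{M-n}$$
is called an {\it affine limit} of complete intersections of degrees $d_1,\ldots,d_c$ in $\PP$.
\end{defin}

The following is a version of the specialization method for affine varieties, cf.\ \cite[Section 3]{ls}.

\begin{utver}\label{pspec}
Assume that a very general smooth weighted complete intersection $X\subset\PP$ of dimension $N\geqslant1$ is $\CH_0$-trivial. Let $Y$ be an affine limit for the same weights and degrees. Let $L\supset\C$ be a field, and let $P\in Y(L)$ be a point at which $Y$ is smooth of dimension $N$. Then $[P]=0$ in $\CH_0(Y_L)$.
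\end{utver}

\begin{proof}
{\bf I.} Choose $K>\max_j l_j$, and put $f'_j=F_j+t^KH_j$. Here $H_j$ is a linear combination of all monomials of weighted degree at most $d_j$, and the coefficients of $H_1,\ldots,H_c$ are elements of $\C[[t]]$ algebraically independent over $\C(t)$. The homogenizations of the $f'_j$ define a scheme $X'\subset\PP_\Omega$ over the field of Puiseux series $\Omega=\bigcup_e\C((t^{1/e}))$.

The coefficients of the $f'_j$ are algebraically independent over $\Q$. Both $\C$ and $\Omega$ are algebraically closed of cardinality continuum. Hence some field isomorphism $\C\to\Omega$ takes the equations of $X$ to those of $X'$, and $X'$ is $\CH_0$-trivial over $\Omega$.

Let $U\subset X'$ be the open set where $\xi_0,x_1,\ldots,x_n$ do not vanish. Its complement contains an $\Omega$-point, which generates $\CH_0(X'_{L'})$ for every field $L'\supset\Omega$. Therefore $\CH_0(U_{L'})=0$.

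{\bf II.} After the substitution, the equations $t^{-l_j}f'_j=0$ define a subscheme $\mathcal U$ of $T\times\A^{M-n}$ over $\C[[t]]$. Its special fiber is $Y$. Its fiber over $\Omega$ is $U$, because the substitution is invertible over $\C((t))$.

The Jacobian matrix of $\Phi_1,\ldots,\Phi_c$ has rank $c$ at $P$. So $P$ lifts to a point $\tilde P\in\mathcal U(L[[t]])$ by Hensel's lemma. By Step I, the class of $\tilde P$ vanishes over $L'=\bigcup_eL((t^{1/e}))$, and hence over $L((t^{1/e}))$ for some $e$. Now apply the specialization homomorphism of Chow groups over the discrete valuation ring $L[[t^{1/e}]]$. It requires no properness \cite[Section 20.3]{fulton}, and it takes $[\tilde P]$ to $[P]$.
\end{proof}

\section{Model varieties}\label{smodel}

From now on we fix a transcendental number $s\in\C$, and denote the standard basis of $\Z^n$ by $e_1,\ldots,e_n$.

\begin{defin}\label{defmodel}
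A {\it model variety} is a hypersurface $Y\subset T\times\A^r$ of the form
$$\sum_{i=1}^rx^{m_i}z_i^2+sG(x)-x^b=0,\qquad G=\sum_{j=1}^lx^{b_j}g_j(x)^2,$$
subject to the following conditions.

1. The exponents $m_1,\ldots,m_r,b_1,\ldots,b_l\in\Z^n$ are pairwise distinct modulo 2, and $b$ is congruent to one of the $m_i$.

2. Every $g_j$ is a non-empty sum of monomials with coefficient 1, whose exponents are pairwise distinct modulo 2.

3. The point $b$ is interior to the convex hull of $\bigcup_j(b_j+2\supp g_j)$.
\end{defin}

\subsection{The symbol vanishes at infinity}

\begin{lemma}\label{linfinity}
Let $Y$ be a model variety, and let $E\supset\C$ be complete for a discrete valuation $v$ trivial on $\C$. If $(x,z)\in Y(E)$ and $\alpha(x)\ne0$, then $v(x_i)=0$ and $v(z_i)\geqslant0$ for all $i$.
\end{lemma}

\begin{proof}
Consider the linear function $\ell(u)=v(x^u)$ on $\Z^n$. Lemma \ref{lpfister}.2 and condition 2 give $v(g_j)=\min\ell(\supp g_j)$. The equation of $Y$ reads
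$$x^b=\sum\nolimits_ix^{m_i}z_i^2+\sum\nolimits_jx^{b_j}(\sqrt s\,g_j)^2.$$
By the same lemma and condition 1, every term on the right has valuation at least $\ell(b)$. Thus $\ell\geqslant\ell(b)$ on each of the sets $b_j+2\supp g_j$. Condition 3 forces $\ell=0$, and then $v(z_i^2)\geqslant0$ for all $i$.
\end{proof}

Because of this, the symbol can be evaluated on rational equivalence classes, although $Y$ is not proper. This is an affine form of Merkurjev's pairing \cite{merk}.

\begin{utver}\label{ppairing}
Let $Y$ be a model variety and $L\supset\C$ a field. Sending a closed point $P\in Y_L$ to $N_{L(P)/L}\,\alpha(x(P))$ defines a homomorphism $\theta:\CH_0(Y_L)\to k_n(L)$.
\end{utver}

\begin{proof}
Let $C\subset Y_L$ be a closed integral curve and $f\in L(C)^*$. Let $\tilde C$ be the normalization of $C$, and let $\bar C\supset\tilde C$ be its smooth projective model. We apply $(*)$ to the class $\beta=\{f,x_1,\ldots,x_n\}$ on $\bar C$.

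At a point $P\in\tilde C$ the functions $x_i$ are units, so $\partial_P\beta=v_P(f)\,\alpha(x(P))$. By the projection formula, these points contribute $\theta(\mathop{\rm div}f)$ to the sum.

At a point $P\in\bar C\setminus\tilde C$, one of the functions $x_i^{\pm1},z_i$ has a pole. By Lemma \ref{linfinity}, the symbol $\alpha(x)$ vanishes in the completion of $L(C)$ at $P$. Hence $\partial_P\beta=0$.

Therefore $\theta(\mathop{\rm div}f)=0$.
\end{proof}

\subsection{The symbol does not vanish identically}

\begin{utver}\label{pnonzero}
For every model variety $Y$, there exist a field $L\supset\C$ and a smooth point $P\in Y(L)$ such that $[P]\ne0$ in $\CH_0(Y_L)$.
\end{utver}

\begin{proof}
Extend the $s$-adic valuation of $\Q(s)$ to a valuation $v$ of $\C$. Its value group $\Gamma$ is divisible, and its residue field has characteristic zero. Extend $v$ further to $\C(x_1,\ldots,x_n)$ by
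$$v\Bigl(\sum\nolimits_u\gamma_ux^u\Bigr)=\min\nolimits_u\bigl(v(\gamma_u),u\bigr)\in\Gamma\times\Z^n,$$
where the order is lexicographic. Let $L$ be the henselization of this valued field. It has the same value group.

Since $G$ has integer coefficients, we have $v(sG/x^b)>0$. Thus $1-sG/x^b=\rho^2$ for some $\rho\in L^*$. Take $i$ with $m_i\equiv b$ modulo 2, put $z_i=\rho\,x^{(b-m_i)/2}$, and put the other coordinates $z_j$ equal to zero. This is a point $P\in Y(L)$. It is smooth, because $z_i\ne0$.

We have $\theta([P])=\{x_1,\ldots,x_n\}\in k_n(L)$. To see that this is non-zero, note that the value group modulo 2 is $(\Z/2)^n$, and consider the map
$$k_n(L)\to\Lambda^n(\Z/2)^n,\qquad\{f_1,\ldots,f_n\}\mapsto v(f_1)\wedge\cdots\wedge v(f_n).$$
It is well defined, since the values $v(f)$ and $v(1-f)$ are equal unless one of them is zero. It takes $\theta([P])$ to $e_1\wedge\cdots\wedge e_n\ne0$.
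\end{proof}

By Propositions \ref{pspec} and \ref{pnonzero}, Theorem \ref{thmain} reduces to finding an affine limit isomorphic to a model variety of dimension $N$.

\section{Chains of squares: two instances}\label{schain}

A model variety has large degree, and its equation involves negative powers of $x$. We lower the degree by introducing new coordinates $y_i$ that stand for monomials $\mu_i(x)$. No further equations are available to impose $y_i=\mu_i$. Instead, we impose these relations one after another in the limit, each at its own scale.

\begin{defin}\label{defchain}
Let $Y$ be a model variety. A {\it chain of squares} for $Y$ consists of polynomials $P_1,\ldots,P_r,R\in\C[x,y_1,\ldots,y_r]$ and Laurent polynomials $\mu_1,\ldots,\mu_r\in\C[x^{\pm1}]$ such that $P_i$ does not depend on $y_{i+1},\ldots,y_r$, and
$$P_i(x,\mu_1,\ldots,\mu_{i-1},y_i)=x^{m_i}(y_i-\mu_i)^2,\qquad R(x,\mu_1,\ldots,\mu_r)=sG-x^b.$$
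Its {\it degree} is the largest weighted degree of $P_1,\ldots,P_r,R$.
\end{defin}

\begin{lemma}\label{lchain}
Put $\lambda_i=3^{r-i}$ and
$$F=\sum\nolimits_it^{2\lambda_1-2\lambda_i}P_i+t^{2\lambda_1}R.$$
The substitution $y_i=\mu_i+t^{\lambda_i}z_i$ takes $F$ to $t^{2\lambda_1}(\Phi+O(t))$, where $\Phi=0$ is the equation of $Y$.
\end{lemma}

\begin{proof}
The substitution takes $R$ to $sG-x^b+O(t)$, and $P_1$ to $t^{2\lambda_1}x^{m_1}z_1^2$. For $i>1$, it takes $P_i$ to $t^{2\lambda_i}x^{m_i}z_i^2+O(t^{\lambda_{i-1}})$, and $\lambda_{i-1}>2\lambda_i$.
\end{proof}

\subsection{The sextic chain}
We call a coordinate {\it light} if its weight is 1, and {\it heavy} otherwise.

\begin{utver}\label{psextic}
Let $d\geqslant6$ and $N\geqslant4$. Consider $N+1$ coordinates, of which $q$ are light and at most $q+1$ are heavy. Assume that every heavy weight $a$ satisfies $2a\leqslant d-2$, except possibly for one coordinate $w$ of weight $d/2$. Then some model variety of dimension $N$ has a chain of squares of degree at most $d$ in these coordinates.
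\end{utver}

\begin{proof}
{\bf I. The coordinates.} From $5\leqslant N+1\leqslant2q+1$ we get $q\geqslant2$. Put $n=\lfloor(q+3)/2\rfloor$. Then $q\leqslant2n-2$, and either $n=q=2$, or $n\geqslant3$ and $2n-3\leqslant q$. So we can name some of the light coordinates $x_1,\ldots,x_n$ and $v_4,\ldots,v_n$, the latter list being empty for $n\leqslant3$.

There are $r=N+1-n$ coordinates other than the $x_i$. We have
$$r\leqslant2q+1-n\leqslant3n-3\leqslant n+\tbinom n2,$$
where the last inequality is equivalent to $(n-2)(n-3)\geqslant0$. Moreover, $r\geqslant(N-2)/2\geqslant1$, because $q\leqslant N+1$. If $w$ is present, then $q\leqslant N$, and so $r\geqslant(N-1)/2>1$.

There are exactly $n+\binom n2$ squarefree monomials in $x$ of degree at most 2 other than $x_1x_2$. So we can assign distinct such monomials $\nu_y$ to the $r$ coordinates $y$ in such a way that

-- $\nu_w=1$, if $w$ is present;

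-- one of the $\nu_y$ equals $1$ if $n=2$, and equals $x_3$ if $n\geqslant3$.

{\bf II. The chain.} To the coordinate $v_i$ we attach $\mu=x_i^{-1}$ and $P=\nu_{v_i}(x_iv_i-1)^2$. To each remaining coordinate $y$ we attach $\mu=0$ and $P=\nu_yy^2$. These polynomials have weighted degree at most $d$, and their order in the chain is irrelevant. Finally, put $R=s\,x_1x_2\,\tilde g^2-x^b$, where
$$\begin{array}{lll}
\tilde g=1+x_1+x_2+x_1x_2,&x^b=x_1^2x_2^2&\mbox{ if }n=2,\\[1mm]
\tilde g=1+x_1x_2+x_1x_3+x_2x_3+\sum_{i\geqslant4}(x_i+x_1v_i),&x^b=x_1^2x_2^2x_3&\mbox{ if }n\geqslant3.
\end{array}$$
The degree of $R$ is 6.

{\bf III. The model.} We have $G=x_1x_2\,g^2$, where $g$ is obtained from $\tilde g$ by setting $v_i=x_i^{-1}$. Condition 1 of Definition \ref{defmodel} holds by the choice of the $\nu_y$, and condition 2 is visible from the formulas.

Condition 3 asks that the point $o=(b-e_1-e_2)/2$ be interior to the convex hull of $\supp g$. For $n=2$, it is the center of the unit square. For $n\geqslant3$, it is the barycenter of the tetrahedron with vertices $0,\,e_1+e_2,\,e_1+e_3,\,e_2+e_3$. Suppose that a linear function $\ell$ satisfies $\ell\geqslant\ell(o)$ on $\supp g$. Then $\ell$ is constant on this tetrahedron, so $\ell(e_1)=\ell(e_2)=\ell(e_3)=0$. For $i\geqslant4$, the exponents $e_i$ and $e_1-e_i$ give $\pm\ell(e_i)\geqslant0$. Thus $\ell=0$, as required.
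\end{proof}

\subsection{The quartic chain}
In degree four, a square of a quadric cannot be multiplied by a non-constant monomial. We get around this by rewriting each such product in terms of the coordinates introduced before it.

\begin{utver}\label{pquartic}
For every $N\geqslant4$, some model variety of dimension $N$ has a chain of squares of degree $4$ in $N+1$ light coordinates, with the following property. The last coordinate $w=y_r$ has $\mu_r=0$, does not occur in $R$, and has $P_r=x_1y_1w^2$, where $\mu_1=x_2x_3$.
\end{utver}

\begin{proof}
Write $N+1=3n-4+\epsilon$ with $n\geqslant3$ and $\epsilon\in\{0,1,2\}$. Besides $x_1,\ldots,x_n$, we use the coordinates
$$u_2,\ldots,u_{n-1},\quad v_4,\ldots,v_n,\quad \mbox{the first $\epsilon$ of }y',y'',\quad w,$$
in this order. Their number is $2n-4+\epsilon$. The chain is given by the table below, where the row of $v_n$ is present only for $n\geqslant4$.

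{\small
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{c|c|c|c}
coordinate&$\mu$&$P$&$x^m$\\ \hline
$u_2$&$x_2x_3$&$(u_2-x_2x_3)^2$&$1$\\
$u_i,\ 3\leqslant i<n$&$x_ix_{i+1}$&$x_{i-1}u_i^2-2u_{i-1}x_{i+1}u_i+u_{i-1}x_ix_{i+1}^2$&$x_{i-1}$\\
$v_i,\ 4\leqslant i<n$&$x_i^{-1}$&$(u_{i-1}v_i-x_{i-1})(u_iv_i-x_{i+1})$&$x_{i-1}x_i^2x_{i+1}$\\
$v_n$&$x_n^{-1}$&$(u_{n-1}v_n-x_{n-1})(x_nv_n-1)$&$x_{n-1}x_n^2$\\
$y'$&$0$&$x_n(y')^2$&$x_n$\\
$y''$&$0$&$u_2x_n(y'')^2$&$x_2x_3x_n$\\
$w$&$0$&$x_1u_2w^2$&$x_1x_2x_3$
\end{tabular}
\end{center}
}

\noindent Every $P$ has degree at most 4. Replacing the preceding coordinates $u_j$ with $x_jx_{j+1}$ turns it into $x^m(y-\mu)^2$, where $y$ is the coordinate of its row. Put
$$R=s\Bigl(u_2^3+x_1^3+x_1\sum_{i=2}^nx_i+x_1x_2\sum_{i=4}^nv_i\Bigr)-x_1u_2.$$
In the notation of Definition \ref{defmodel}, all $g_j$ equal 1, we have $b=e_1+e_2+e_3$, and the $b_j$ are
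$$3e_2+3e_3,\qquad3e_1,\qquad e_1+e_i\ \ (2\leqslant i\leqslant n),\qquad e_1+e_2-e_i\ \ (4\leqslant i\leqslant n).$$

{\it Condition 1.} Modulo 2, the exponents $m_i$ and $b_j$ with odd first coordinate are
$$e_1,\qquad e_1+e_i\ \ (2\leqslant i\leqslant n),\qquad e_1+e_2+e_i\ \ (3\leqslant i\leqslant n).$$
The one equal to $b$ comes from $w$. For $n\geqslant4$, the remaining exponents are among
$$0,\qquad e_2,\ldots,e_n,\qquad e_{i-1}+e_{i+1}\ \ (4\leqslant i<n),\qquad e_2+e_3,\qquad e_2+e_3+e_n.$$
For $n=3$, they are among $0,\,e_3,\,e_2,\,e_2+e_3$. In both cases no class occurs twice.

{\it Condition 3.} We have
$$b=\tfrac29(3e_2+3e_3)+\tfrac19(3e_1)+\tfrac13(e_1+e_2)+\tfrac13(e_1+e_3),$$
and these four points are affinely independent. Suppose that a linear function $\ell$ satisfies $\ell(b_j)\geqslant\ell(b)$ for all $j$. Then it is constant on the four points, so it vanishes on $e_1,e_2,e_3$. For $i\geqslant4$, the exponents $e_1+e_i$ and $e_1+e_2-e_i$ give $\pm\ell(e_i)\geqslant0$. Thus $\ell=0$.
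\end{proof}

\section{Weighted complete intersections}\label{swci}

Throughout this section, $X$ is a smooth Fano weighted complete intersection. We denote the numbers of its light and heavy homogeneous coordinates by $p$ and $h$, and put $d=d_c$. Note that all $d_j\geqslant2$, because no equation vanishes identically and no degree is a weight.

\subsection{Light coordinates are plentiful}
For $k\geqslant2$, let $A_k$ be the number of coordinates whose weight is divisible by $k$. Let $D_k$ be the number of equations whose degree is a {\it proper} multiple of $k$, i.e.\ is divisible by $k$ and greater than $k$.

\begin{lemma}\label{lregular}
We have $A_k\leqslant D_k$. In particular, $2a\leqslant d$ for every heavy weight $a$.
\end{lemma}

\begin{proof}
The locus $\PP_k$ has dimension $A_k-1$ and misses $X$. So at least $A_k$ of the equations do not vanish on it identically. The degree of such an equation is a sum of weights divisible by $k$. This sum has at least two terms, because no degree is a weight.
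\end{proof}

Let $\varphi$ be Euler's function, and let $\omega(m)$ be the number of primes that divide $m$ and differ from $m$. Put
$$\Sigma=\sum\nolimits_j\bigl(\varphi(d_j)-\omega(d_j)\bigr).$$
The following refines the inequality $p\geqslant c+1$, for which see \cite{pst}.

\begin{lemma}\label{lcount}
1. We have $p-1\geqslant c+\Sigma$.

2. The number of coordinates of weight at least $4$ does not exceed $\Sigma$. In particular, $\Sigma\geqslant0$.
\end{lemma}

\begin{proof}
1. We use the identity $m=\sum_{k|m}\varphi(k)$, the fact that every heavy weight has a prime divisor, and Lemma \ref{lregular}:
\begin{align*}
\sum_{a_i>1}a_i&=h+\sum_{k\geqslant2}\varphi(k)A_k\leqslant\sum_{k\ \rm prime}D_k+\sum_{k\geqslant2}\varphi(k)D_k\\
&=\sum_j\bigl(\omega(d_j)+d_j-1-\varphi(d_j)\bigr)=\sum_jd_j-c-\Sigma.
\end{align*}
The Fano condition reads $p-1\geqslant\sum_jd_j-\sum_{a_i>1}a_i$, and the claim follows.

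2. Let $\mathcal K$ consist of $4,6,9$ and all primes greater than 3. Every integer $a\geqslant4$ has a divisor in $\mathcal K$. So the number in question is at most $\sum_{k\in\mathcal K}D_k$. It is therefore enough to prove, for $m\geqslant2$, that
$$\tau(m):=\#\{k:\ k|m,\ k<m,\ k\mbox{ is prime or }k\in\{4,6,9\}\}\leqslant\varphi(m).$$
If $m$ has $e\geqslant3$ distinct prime factors, then $\varphi(m)\geqslant2\cdot4^{e-2}\geqslant e+3\geqslant\tau(m)$. Otherwise $\tau(m)\leqslant5$, and the only $m\geqslant2$ with $\varphi(m)<5$ are the following:
$$\begin{array}{c|cccccccc}
m&2&3&4&5&6&8&10&12\\ \hline
\tau(m)&0&0&1&0&2&2&2&4\\
\varphi(m)&1&2&2&4&2&4&4&4
\end{array}$$
The inequality holds in each of these cases.
\end{proof}

\subsection{Reduction to one equation}
By Lemma \ref{lcount}, we may assume that $a_0=1$. We pass to the chart $\xi_0\ne0$, which has $p-1$ light and $h$ heavy coordinates. In an affine limit, the $j$-th equation may be chosen to be $y=0$, for any coordinate $y$ of weight at most $d_j$. We dispose of all equations but the last in this way.

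\begin{utver}\label{preduce}
Assume that $d\geqslant4$. One can assign to the equations $j=1,\ldots,c-1$ distinct affine coordinates of weights at most $d_j$, so that the remaining $N+1$ coordinates have the following properties.

1. If $q$ of them are light, then at most $q+1$ are heavy.

2. Every remaining heavy weight $a$ satisfies $2a\leqslant d-2$, except possibly for one coordinate of weight $d/2$.

3. The number of assigned heavy coordinates is the largest possible.
\end{utver}

\begin{proof}
Call a set of heavy coordinates {\it removable} if its elements can be assigned to distinct equations $j<c$ of degrees not smaller than their weights. Let $\kappa$ be the largest size of a removable set. Removable sets are the independent sets of a transversal matroid, so each of them is contained in a removable set of size $\kappa$.

Let $h_a$ be the number of coordinates of weight $a\geqslant2$. By Lemma \ref{lregular}, at least $h_a$ degrees are proper multiples of $a$. Hence any $h_a-1$ of these coordinates form a removable set, and all $h_a$ of them do if $a$ does not divide $d$. In particular, $h_a\leqslant\kappa+1$.

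The only heavy weight that can violate $2a\leqslant d-2$ is $a=\lfloor d/2\rfloor$. If $d$ is odd, this weight does not divide $d$, and we start with the set of all coordinates of this weight. If $d$ is even, we start with all of them but one. We extend this set to a removable set of size $\kappa$, and assign light coordinates to the other $c-1-\kappa$ equations. There are enough of these by Lemma \ref{lcount}.1. This gives Parts 2 and 3.

For Part 1, Lemma \ref{lcount}.1 gives
$$q=(p-1)-(c-1-\kappa)\geqslant\kappa+1+\Sigma.$$
By Lemma \ref{lcount}.2, the number of remaining heavy coordinates is
$$h-\kappa\leqslant h_2+h_3+\Sigma-\kappa\leqslant\kappa+2+\Sigma\leqslant q+1.\qedhere$$
\end{proof}

\begin{exa}
Part 1 is sharp. The intersection of two sextics in $\PP(1^3,2^2,3^2)$ is a Fano fourfold for which two light and three heavy coordinates remain. The chain of Proposition \ref{psextic} then uses all three available monomials $1,x_1,x_2$.
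\end{exa}

\subsection{Proof of the theorems}\label{sproof}

{\it Proof of Theorem \ref{thmain}.} We have $d\geqslant4$: by assumption if $X$ is ordinary, and by Lemma \ref{lregular} otherwise. By Propositions \ref{pspec} and \ref{pnonzero}, it is enough to find an affine limit isomorphic to a model variety of dimension $N$.

Apply Proposition \ref{preduce}. For $j<c$, let $F_j$ be the coordinate assigned to the $j$-th equation. In Definition \ref{deflimit}, we take $\mu=0$ and $\lambda=0$ for these coordinates. It remains to choose $F_c$ as a polynomial in the remaining $N+1$ coordinates. We have three cases.

{\bf I.} Assume $d\geqslant6$. Proposition \ref{psextic} gives a chain of squares of degree at most $d$ in the remaining coordinates. We take for $F_c$ the polynomial $F$ of Lemma \ref{lchain}, and the limit is a model variety.

{\bf II.} Assume that $d$ is 4 or 5, and no heavy coordinate remains. We do the same with the chain of Proposition \ref{pquartic}.

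{\bf III.} Assume that $d$ is 4 or 5, and some heavy coordinate $w$ remains. By Proposition \ref{preduce}.2, we have $d=4$, and $w$ is the only remaining heavy coordinate. All heavy weights equal 2 by Lemma \ref{lregular}, so a heavy coordinate can be assigned to any equation. Proposition \ref{preduce}.3 then shows that all $c-1$ assigned coordinates are heavy, so $h=c$. By Lemma \ref{lregular}, all equations are quartics. Since $X$ is not a quartic double cover, we have $c\geqslant2$.

Take the chain of Proposition \ref{pquartic}, letting our coordinate $w$ of weight 2 play the role of its last coordinate. Only one polynomial of the chain now has weighted degree above 4, namely $P_r=x_1y_1w^2$. To repair this, we use the coordinate $w'$ assigned to the first equation, which also has weight 2. We replace
$$F_1=w'\ \mbox{ with }\ F_1=w'-x_1y_1w,\qquad\mbox{and}\qquad P_r\ \mbox{ with }\ ww'.$$
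Both new polynomials have weighted degree 4. Define $F_c$ by the formula of Lemma \ref{lchain}, and add $w'=tz'$ to its substitution, which already contains $w=tz_r$ and $y_1=x_2x_3+O(t)$.

The first equation of the limit is $z'=x_1x_2x_3z_r$. The last one is the equation of the model variety with its term $x_1x_2x_3z_r^2$ replaced by $z_rz'$. Eliminating $z'$, we see that the limit is again isomorphic to the model variety.\hfill$\square$

\vspace{1ex}

{\it Proof of Theorem \ref{thdp}.} Apply Theorem \ref{thmain} to sextics in $\PP(1^N,2,3)$, and to hypersurfaces of degree $2a\geqslant6$ in $\PP(1^{N+1},a)$. After completing the square, the latter are the double covers of $\PP^N$ branched in degree $2a$.\hfill$\square$

\begin{rem}
Case III shows where the construction stops for quartic double covers. There is no second equation to supply $w'$, so $w^2$ has to enter with the coefficient 1. That class modulo 2 is already taken by the first square $(u_2-x_2x_3)^2$ of the quartic chain.
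\end{rem}

\end{document}
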